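# The optimal diameter gap for quotients of the unit sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorodski, Lange, Lytchak and Mendes proved that an isometric quotient of a unit sphere of dimension at least two is a point or has diameter at least a universal constant. We determine the optimal constant. We also determine the least possible diameter in a set of dimensions of density one. Finally, we show that a quotient of dimension $c$ has diameter at least $\pi/2-O(c^{-1/4})$, and that this exponent is sharp. This proves a conjecture of Dunbar, Greenwald, McGowan and Searle.

## 1. Introduction

Let $V=\mathbb R^N$ with $N\ge3$. Throughout, $G\subset O(N)$ is a closed subgroup that is not transitive on $\mathbb S^{N-1}$. Closedness is no restriction, since passing to the closure does not change the diameter of the quotient. Put $D(G)=\operatorname{diam}(\mathbb S^{N-1}/G)$, so that
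$$\cos D(G)=\min_{|x|=|y|=1}\ \max_{g\in G}\ \langle gx,y\rangle .$$
Let $\varepsilon(N)$ be the infimum of $D(G)$ over all such $G$, and put
$$\varepsilon_0=\tfrac12\arccos\frac{\tan(3\pi/10)}{\sqrt3}=0.3261\ldots$$

### Previous results

- Greenwald [Grw] proved that $\varepsilon(N)>0$. The main theorem of [GLLM] states that $\inf_N\varepsilon(N)>0$. No value is given there, except for a bound of about $1/30$ for connected groups.
- The bound $D(G)\ge\varepsilon_0$ was known for free actions of finite groups [Mc], and for $N=4$ and certain actions of low cohomogeneity [DGMS].
- Dunbar, Greenwald, McGowan and Searle conjectured that $D(G)$ tends to $\pi/2$ as the cohomogeneity of an irreducible action grows [DGMS, Conjecture C, stated for even-dimensional spheres]. Green [Gre] proved this for finite groups, with $\cos D(G)\le C(\log N)^{-1/2}$.
- Chen, Deng and Zhang [CDZ] extended the qualitative gap to irreducible symmetric spaces of fixed rank, using [GLLM] for spheres. They also obtained the diameter bound $1/2$ for non-transitive positive-dimensional groups on complex and quaternionic projective spaces of large dimension.

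### New results

Let $\mathrm{Pin}(2)$ be the normalizer of $U(1)$ in $Sp(1)$, and let $2T,2O,2I$ be the binary polyhedral groups. Let $G_*=\mathrm{Pin}(2)\cdot 2I$ act on $\mathbb H=\mathbb R^4$ by left and right multiplication.

**Theorem A.** *For all $N\ge3$ and all $G$ we have $D(G)\ge\varepsilon_0$, and $D(G_*)=\varepsilon_0$. Moreover,*
$$D(G)\ge\arcsin\tfrac13=0.3398\ldots$$
*unless $N=4$ and $G$ is conjugate to a subgroup of $G_*$.*

**Theorem B.** *There is an absolute constant $C$ such that, with $c=\dim(\mathbb S^{N-1}/G)$,*
$$\cos D(G)\le C\,c^{-1/4}.$$
*The exponent $1/4$ is optimal. If $G$ is finite, then $\cos D(G)\le C\,N^{-1/2}\log N$, which is optimal up to the logarithm.*

**Theorem C.** *There is an absolute constant $C$ such that, if $p$ is the least prime factor of $N$ and $N\ge Cp^2$, then*
$$\varepsilon(N)=\arccos\frac1{\sqrt p}.$$
*For all sufficiently large $N$ we have $\varepsilon(N)\ge\pi/4$, with equality exactly when $N$ is even.*

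Green finds a point far from any *prescribed* orbit, and his logarithmic rate is sharp for that problem. Theorem B gains by choosing both orbits.

The normal-subgroup reduction below comes from [GLLM], and the use of the highest weight orbit comes from [GS, GLLM]. Bernstein's inequality is applied to quartic invariants in [CDZ]. Lemma 5 is a version of an inequality of Barvinok [Ba]. Like [GLLM] and [Gre], we use the classification of finite simple groups. The letter $C$ denotes absolute constants, which we do not compute.

## 2. Preliminaries

**Lemma 1.** *If a $G$-invariant polynomial of degree at most $k$ is nonconstant on the sphere, then $D(G)\ge\pi/k$.*

*Proof.* Normalize the polynomial $f$ to have range $[-1,1]$ on the sphere. On a great circle it is a trigonometric polynomial of degree at most $k$. The Bernstein–Szegő inequality [BE, §5.1] gives $f'^2+k^2f^2\le k^2$. Thus $\arccos f$ is an invariant $k$-Lipschitz function with range $[0,\pi]$. ∎

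Call a subgroup of $O(V)$ *scalar* if its real linear span is a division algebra.

Let $K$ be a closed normal subgroup of $G$. Write the isotypic components of $V|_K$ as matrix spaces $F_j^{\,l_j\times m_j}$. Here $K$ acts on each column irreducibly, with commutant $F_j\in\{\mathbb R,\mathbb C,\mathbb H\}$.

**Lemma 2.** *With $M=\sum_j\min(l_j,m_j)$, we have $\cos D(G)\le M^{-1/2}$. In particular, if $D(G)<\pi/4$, then every closed normal subgroup of $G$ is irreducible or scalar.*

*Proof.* The union of the irreducible $K$-submodules is $G$-invariant. It consists of the matrices of rank at most one that lie in a single component. Let $y$ be the unit vector whose $M$ diagonal entries all equal $M^{-1/2}$. Its inner product with any unit vector of that union is at most $M^{-1/2}$. If $M=1$, there is only one component, and $m_1=1$ or $l_1=1$. ∎

If $G$ is reducible, then $D(G)\ge\pi/2$. Enlarging $G$ cannot increase $D(G)$. We also use the following consequence of a theorem of Montgomery and Samelson [MS].

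> **(MS)** If a compact linear group is transitive on $\mathbb S^{N-1}$ with $N\ge5$, then so is one of the simple factors of its identity component.

Finally, for a symmetric matrix $A$, the mean of $\langle Ay,y\rangle^2$ over the sphere is
$$\frac{(\operatorname{tr}A)^2+2\operatorname{tr}A^2}{N(N+2)}.\tag{1}$$

## 3. Irreducible identity component

**Proposition 3.** *If $K=G^0$ is irreducible, then $D(G)\ge\pi/6$. If also $N\notin\{5,8,14,26\}$, then $D(G)\ge\pi/4$.*

Connected irreducible groups are transitive when $N\le4$, so $N\ge5$.

We use two standard facts about an irreducible complex $K$-module with highest weight $\lambda\neq0$. They hold for any invariant inner product on $\mathfrak k$.

- The unit highest weight vectors, for all choices of maximal torus and positive roots, form one $K$-orbit.
- The eigenvalues of a unit vector $X\in\mathfrak k$ have modulus at most $|\lambda|$. An eigenvector with eigenvalue $i|\lambda|$ is a highest weight vector for a suitable choice.

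### 3.1. Reductions

Suppose that $V$ has complex type, with complex structure $I$. Let $X_a$ be a basis of $\mathfrak k$ that is orthonormal for the trace form. The quartic $\sum_a\langle X_ay,Iy\rangle^2$ is $G$-invariant. On the sphere it takes the value $|\lambda|^2$ exactly at the highest weight vectors. Since $K$ is not transitive, it is nonconstant, and $D(G)\ge\pi/4$.

If $V$ has quaternionic type, adjoin the commuting $Sp(1)$ to $G$. By (MS) the new group is still non-transitive.

We may therefore assume that $V$ has real type, so $K$ is semisimple. Take a unit highest weight vector $v\in V_{\mathbb C}$ and put $x_0=(v+\bar v)/\sqrt2$. Since $G$ normalizes $K$, **the orbit $Kx_0$ is $G$-invariant**. It suffices to find a point far from $Kx_0$, or a nonconstant invariant quartic.

The module $V_{\mathbb C}$ is a tensor product of self-dual modules for the simple factors of $K$. An even number of these are quaternionic.

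Suppose that the factors can be grouped so that $V=V_1\otimes_{\mathbb R}V_2$, with both $V_i$ nontrivial and of real type. Then $x_0=(a_1\otimes a_2-b_1\otimes b_2)/\sqrt2$ for orthonormal pairs $a_i,b_i\in V_i$. Every unit tensor of rank one has distance at least $\pi/4$ from $Kx_0$.

Otherwise $K$ is simple, or it has exactly two factors, both quaternionic. In the latter case $V=\mathbb H^{l\times m}$ and $x_0$ has rank one. If $l,m\ge2$, the proof of Lemma 2 gives a point at distance at least $\pi/4$ from $Kx_0$.

Two cases remain: $K$ is simple, or $K=Sp(1)\cdot K'$ with $Sp(1)$ scalar and $K'$ simple.

### 3.2. Isotropy representations

Suppose that $V$ is the isotropy representation of an irreducible symmetric space. Its rank is at least two. Let $\mathfrak a\subset V$ be a maximal abelian subspace, with restricted root system $\Sigma$.

By the two facts above, $Kx_0$ is the set of unit vectors $y$ that maximize $\max_{|X|=1}|Xy|$. For $y\in\mathfrak a$, and the metric given by the Killing form, this quantity equals $\max_{\alpha\in\Sigma}|\alpha(y)|$. Thus $Kx_0\cap\mathfrak a$ consists of the directions of the longest roots. The distance from a point of $\mathfrak a$ to an orbit is attained in $\mathfrak a$.

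Scale the longest roots to have squared length $2$. Their inner products are then integers. Unless $\Sigma$ is $A_2$ or $G_2$, there are two orthogonal longest roots $\alpha,\beta$. For every longest root $\gamma$, the integer $\langle\alpha+\beta,\gamma\rangle$ is at most $\sqrt8$, hence at most $2$. So $(\alpha+\beta)/2$ has distance at least $\pi/4$ from $Kx_0$.

For $A_2$ and $G_2$ the longest roots form a regular hexagon, which gives distance $\pi/6$. The corresponding symmetric spaces have dimension $5$, $8$, $14$ or $26$.

The bound $\pi/4$ also follows for
$$Spin(15)\subset Spin(16)\ \text{ on }\mathbb R^{128},\qquad Sp(1)Spin(11)\subset Sp(1)Spin(12)\ \text{ on }\mathbb R^{64}.\tag{2}$$
Indeed, in each pair the larger group acts by an isotropy representation, and the two groups share a highest weight vector.

### 3.3. Notation for a simple Lie algebra

Normalize the long roots to have squared length $2$. Let $\delta$ be the dimension, $h$ the dual Coxeter number, and $X_a$ an orthonormal basis. For a highest weight $\lambda$ put
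$$\ell=|\lambda|^2,\qquad \kappa=\langle\lambda,\lambda+2\rho\rangle .$$
The Casimir identities and the Freudenthal–de Vries formula give
$$\sum_aX_a^2=-\kappa,\qquad \sum_aX_aXX_a=(h-\kappa)X,\qquad \sum_{\alpha>0}\langle\lambda,\alpha\rangle^2=h\ell,\qquad |\rho|^2=\frac{h\delta}{12}.$$
The lists below come from Weyl's dimension formula, which is strictly increasing in each Dynkin label. Modules are listed up to automorphisms of the algebra.

### 3.4. The case $K=Sp(1)\cdot K'$

Regard $V$ as a complex $K'$-module of dimension $n=N/2\ge4$ and highest weight $\lambda$. Let $I_1,I_2,I_3$ be its quaternionic structure. The group $G$ normalizes each factor of $K$, since only one of them is scalar. Hence
$$f(y)=\sum_{a,j}\langle X_ay,I_jy\rangle^2\qquad(X_a\in\mathfrak k')$$
is $G$-invariant. At a highest weight vector, $f\ge\ell$. The matrices $I_jX_a$ are symmetric and traceless, so by (1) the mean of $f$ is $3\kappa/(n+1)$. If $f$ is constant, then
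$$(n+1)\ell\le3\kappa.\tag{3}$$

The algebras $G_2$ and $F_4$ have no irreducible modules of quaternionic type. Put $e=2$ in types $B$ and $C$, and $e=1$ otherwise. Every nonzero $\langle\lambda,\alpha\rangle$ with $\alpha>0$ is at least $1/e$. So $\kappa-\ell=\sum_{\alpha>0}\langle\lambda,\alpha\rangle\le eh\ell$, and (3) gives $n\le 2+3eh$. The quaternionic modules satisfying this bound are the following.

- The natural modules of $\mathfrak{sp}(r)$. These are transitive.
- $(A_1,4)$, $(C_3,14)$, $(A_5,20)$, $(D_6,32)$, $(E_7,56)$. These give the isotropy representations of the five exceptional quaternionic symmetric spaces.
- $(B_5,32)$, which appears in (2).
- $(A_1,6)$, $(A_1,8)$, $(C_2,16)$, $(C_2,20)$, $(B_6,64)$. Here $\kappa/\ell$ equals $7/5,\ 9/7,\ 3,\ 7/3,\ 13$ respectively, and (3) fails.

Lemma 1 and §3.2 finish this case.

### 3.5. The case of simple $K$

Use the $G$-invariant quartic
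$$f(y)=\sum_{a,b}\langle X_ay,X_by\rangle^2 .$$
It is the squared norm of the quadratic form $X\mapsto|Xy|^2$ on $\mathfrak k$. The average of this form over the torus orbit of $x_0$ is $X\mapsto|Xv|^2$. The latter has the eigenvalue $\ell$ once on the Lie algebra of the torus, and the eigenvalue $\langle\lambda,\alpha\rangle/2$ twice for each positive root $\alpha$. By convexity,
$$f(x_0)\ge P:=\ell^2+\tfrac12h\ell .$$

For $A_{ab}=-\frac12(X_aX_b+X_bX_a)$ we have
$$\sum_{a,b}(\operatorname{tr}A_{ab})^2=\frac{N^2\kappa^2}{\delta},\qquad 2\sum_{a,b}\operatorname{tr}A_{ab}^2=N\kappa(2\kappa-h).$$
By (1), the mean of $f$ is
$$Q:=\frac{(N/\delta+2)\kappa^2-h\kappa}{N+2}.$$
If $P>Q$, then $f$ is nonconstant and $D(G)\ge\pi/4$.

For $\mathfrak{su}(2)$ we have $N=2j+1$, $\ell=2j^2$ and $\kappa=2j(j+1)$. The case $j=2$ is an isotropy representation. For $j\ge3$,
$$Q<\tfrac{13}{27}\cdot4j^2(j+1)^2<4j^4<P.$$

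Now let the rank be at least two. Two applications of Cauchy–Schwarz give
$$\kappa^2\le\Big(\ell+\sqrt{h\ell/2}\,\sqrt{2\delta/3}\Big)^2\le P\,(1+2\delta/3).$$
So $P\le Q$ implies $N+2<(N/\delta+2)(1+2\delta/3)$, that is,
$$N<\frac{4\delta^2}{\delta-3}.$$
The modules of real type satisfying this bound are the following.

- Transitive modules: the vector modules of $\mathfrak{so}(m)$, and $(\mathfrak{so}(7),8)$, $(\mathfrak{so}(9),16)$, $(\mathfrak g_2,7)$.
- Isotropy representations: the adjoint modules, $\mathrm{Sym}^2_0$ for $\mathfrak{so}(m)$, $\Lambda^2_0$ for $\mathfrak{sp}(r)$, and $(\mathfrak f_4,26)$, $(\mathfrak{sp}(4),42)$, $(\mathfrak{su}(8),70)$, $(\mathfrak{so}(16),128)$.
- $(\mathfrak{so}(15),128)$, which appears in (2).
- The modules in the following table.

| $\mathfrak k$ | $h$ | $N$ or module | $\ell$ | $\kappa$ | $P\ge$ | $Q\le$ |
|---|---|---|---|---|---|---|
| $\mathfrak{so}(m)$, $5\le m\le9$ | $m-2$ | $\mathrm{Sym}^3_0$ | 9 | $3m+3$ | 94 | 49 |
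| $\mathfrak{so}(m)$, $8\le m\le14$ | $m-2$ | $\Lambda^3$ | 3 | $3m-9$ | 18 | 17 |
| $\mathfrak{so}(5)$ | 3 | 35 | 5 | 12 | 32 | 21 |
| $\mathfrak{so}(5)$ | 3 | 35 | 8 | 16 | 76 | 37 |
| $\mathfrak{so}(5)$ | 3 | 55 | 16 | 28 | 280 | 102 |
| $\mathfrak{so}(6)$ | 4 | 64 | 5 | 15 | 35 | 21 |
| $\mathfrak{so}(7)$ | 5 | 35 | 3 | 12 | 16 | 13 |
| $\mathfrak{so}(7)$ | 5 | 48 | 11/4 | 49/4 | 14 | 12 |
| $\mathfrak{so}(9)$ | 7 | 126 | 4 | 20 | 30 | 17 |
| $\mathfrak{so}(9)$ | 7 | 128 | 3 | 18 | 19 | 13 |
| $\mathfrak{so}(17)$ | 15 | 256 | 2 | 34 | 19 | 16 |
| $\mathfrak{su}(3)$ | 3 | 27 | 8 | 16 | 76 | 46 |
| $\mathfrak{su}(5)$ | 5 | 75 | 4 | 16 | 26 | 16 |
| $\mathfrak{sp}(3)$ | 4 | 70 | 3 | 12 | 15 | 10 |
| $\mathfrak{sp}(3)$ | 4 | 84 | 6 | 18 | 48 | 22 |
| $\mathfrak{sp}(3)$ | 4 | 90 | 4 | 14 | 24 | 13 |
| $\mathfrak{sp}(5)$ | 6 | 165 | 2 | 16 | 10 | 8 |
| $\mathfrak g_2$ | 4 | 27 | 8/3 | 28/3 | 12 | 11 |
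| $\mathfrak g_2$ | 4 | 64 | 14/3 | 14 | 31 | 19 |

In every row $P>Q$. This proves Proposition 3. ∎

## 4. Scalar identity component

**Proposition 4.** *If $N\ge5$ and $G^0$ is scalar, then $D(G)\ge\arcsin\frac13$.*

Suppose that $D(G)<\arcsin\frac13$. In particular $D(G)<\pi/8$.

Choose a division algebra $F\subset\operatorname{End}V$ that contains $G^0$, is closed under transposition, is normalized by $G$, and is maximal with these properties. Adjoin its unit sphere $F^1$ to $G$. The group remains non-transitive, because $N\ge5$.

Let $Z$ be the centre of $F^1$, and let $G_1$ be the centralizer of $F$ in $G$. Then $G_1/Z$ is finite. The subgroup $G_1F^1$ equals $G$, except that it may have index two when $F=\mathbb C$. Since $G$ is irreducible and $N\ge5$, we have $G_1\ne Z$.

Choose a minimal normal subgroup $E/Z$ of $G/Z$ inside $G_1/Z$. By maximality of $F$, the group $EF^1$ is not scalar, so it is irreducible by Lemma 2. Two commuting real division algebras can act jointly irreducibly only in dimension at most four. Hence $E$ is not scalar either. So $E$ is irreducible, and by maximality its commutant is $F$.

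The group $E/Z$ is elementary abelian or a power of a nonabelian simple group $S$.

### 4.1. $E/Z$ is elementary abelian

We first show that $E$ permutes an orthogonal frame of $F$-lines.

If $F=\mathbb C$, then $E$ is nilpotent of class two, and the eigenspaces of a maximal abelian subgroup form such a frame. Otherwise $E$ has centre $\{\pm1\}$ and is an extraspecial $2$-group. Then $V=F\otimes(\mathbb R^2)^{\otimes a}$ with $a\ge1$. The group $E$ is the central product of $a$ dihedral groups of order $8$ and, if $F=\mathbb H$, one quaternion group. The coordinate lines form the frame.

For $g\in E$ and a unit vector $x$, let $\varphi_g(x)$ be the squared length of the projection of $gx$ to $Fx$. This is a quartic polynomial in $x$ and depends only on $gZ$. The polynomial
$$\sum_{gZ\in E/Z}\varphi_g(1-\varphi_g)$$
is $G$-invariant and has degree at most $8$. Its terms are nonnegative on the sphere and vanish on the frame.

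Some $g\in E$ preserves one $F$-line but not all of them. Take any nonscalar element if $F=\mathbb C$, and a noncentral involution otherwise. By connectedness, $\varphi_g$ takes a value in $(0,1)$. So the polynomial is nonconstant, and Lemma 1 gives $D(G)\ge\pi/8$, a contradiction.

### 4.2. $E/Z=S^t$ with $t\ge2$

Write $E=ZL_1\cdots L_t$, where the $L_j$ are commuting quasisimple groups that are conjugate in $G$. Let $A_j$ be the real span of $L_j$, and put $K_j=(A_j\cap O(V))^0$.

Each $K_j$ is nonabelian. Otherwise $A_j$ would be a product of copies of $\mathbb R$, $\mathbb C$ and $M_2(\mathbb R)$, and $L_j$ would be solvable.

No $K_j$ is irreducible. If $K_1$ were, then $A_2$ would be a division algebra. So would its conjugate $A_1$, which forces $N\le4$.

The group $G$ normalizes $K=K_1\cdots K_t$. By (MS), $GK$ is non-transitive. Its identity component is not scalar, since it contains two commuting nonabelian subgroups. Lemma 2 and Proposition 3 give $D(G)\ge D(GK)\ge\pi/6$, a contradiction.

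### 4.3. $E/Z=S$

The quasisimple group $L=[E,E]$ is irreducible with commutant $F$, by the argument used for $E$. Hence $\Gamma=G/F^1$ satisfies $S\le\Gamma\le\operatorname{Aut}S$.

The module $V$ corresponds to an irreducible complex character of $L$ of type $F$. Its degree is $d=N$ if $F=\mathbb R$, and $d=N/2$ otherwise.

**Claim.** *Every $\Gamma$-orbit of $F$-lines has more than $T_F(d)$ elements, where*
$$T_{\mathbb R}(d)=\tfrac52\,3^{d-1},\qquad T_{\mathbb C}(d)=9^{d-1},\qquad T_{\mathbb H}(d)=\frac{9^{d-1}}{8d-7}.$$

Every unit vector is within Euclidean distance $\sin D(G)<1/3$ of some line in the orbit. The squared distance from a random unit vector to a fixed line has the distribution $\mathrm{Beta}\big(\frac{N-e}2,\frac e2\big)$, where $e=\dim_{\mathbb R}F$. For $F=\mathbb C$ or $\mathbb H$, it is at most $1/9$ with probability exactly $1/T_F(d)$. For $F=\mathbb R$, put $a=(d-1)/2\ge2$. Since $aB(a,\frac12)\ge\frac83$, the probability is at most
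$$\frac3{\sqrt8}\cdot\frac{9^{-a}}{aB(a,\frac12)}<\frac25\,3^{1-d}.$$
This proves the claim.

In particular,
$$|\operatorname{Aut}S|>T_F(d)\ge3^{d-1}.\tag{4}$$

The natural module of $A_{d+1}$, with $d\ge5$, has an $S$-invariant set of $d+1$ lines. It therefore has a $\Gamma$-orbit of at most $4(d+1)$ lines, contrary to the claim. For $m\ge12$, every other nontrivial irreducible projective representation of $A_m$ has degree at least $\min\{m(m-3)/4,\ 2^{\lfloor(m-2)/2\rfloor}\}$ [Ra, KT]. This contradicts (4).

For the other simple groups, the least degree $d_0(S)$ of a nontrivial complex projective representation is tabulated in [TZ] (classical groups), [Lü] (exceptional groups) and [At] (sporadic groups). The inequality $|\operatorname{Aut}S|>3^{d_0(S)-1}$ leaves the following groups, in Atlas notation:

- $A_m$ for $5\le m\le11$, and $L_2(q)$ for $q=7,8,11,13,17,19$;
- $L_3(4)$, $U_3(3)$, $U_3(4)$, $U_4(2)$, $U_4(3)$, $U_5(2)$, $U_6(2)$;
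- $S_4(5)$, $S_6(2)$, $S_6(3)$, $O_8^+(2)$, $G_2(3)$, $G_2(4)$;
- $M_{12}$, $M_{22}$, $J_2$, $Suz$, $Co_1$, $Co_2$, $Co_3$.

The character degrees and Frobenius–Schur indicators of all their covers are in [At]; see also [HM]. Apart from the natural modules just treated, the characters with $N\ge5$ and $|\operatorname{Aut}S|>T_F(d)$ are those in the next two tables. In each case we exhibit an orbit that contradicts the claim.

**Orbits from subgroups.** If $H\le S$ fixes an $F$-line, then the orbit of that line has at most $|\operatorname{Aut}S|/|H|$ elements. We use three kinds of subgroup.

- If $F=\mathbb C$ or $\mathbb H$, every cyclic subgroup fixes a line.
- If $F=\mathbb R$ and $d$ is odd, every Sylow subgroup fixes a line. Indeed, irreducible real representations of a group of prime power order have dimension one or even dimension.
- If $F=\mathbb R$ and $L=S$, every Klein four-group fixes a line.

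| $F$ | $L$ | $d$ | $\lvert\operatorname{Aut}S\rvert/\lvert H\rvert$ | $T_F(d)\ge$ |
|---|---|---|---|---|
| $\mathbb C$ | $L_2(7)$ | 3 | $336/7$ | 81 |
| $\mathbb C$ | $2.A_7$ | 4 | $5040/7$ | 729 |
| $\mathbb C$ | $U_4(2)$ | 5 | $51840/9$ | 6561 |
| $\mathbb C$ | $6.L_3(4)$ | 6 | $241920/7$ | 59049 |
| $\mathbb H$ | $2.L_2(13)$ | 6 | $2184/13$ | 1440 |
| $\mathbb H$ | $U_3(3)$ | 6 | $12096/12$ | 1440 |
| $\mathbb H$ | $U_5(2)$ | 10 | $27371520/11$ | $5\cdot10^6$ |
| $\mathbb H$ | $2.G_2(4)$ | 12 | $503193600/13$ | $3\cdot10^8$ |
| $\mathbb R$ | $L_2(13)$ | 7 | $2184/13$ | 1822 |
| $\mathbb R$ | $U_3(3)$ | 7 | $12096/32$ | 1822 |
| $\mathbb R$ | $M_{12}$ | 11 | $190080/11$ | $10^5$ |
| $\mathbb R$ | $S_4(5)$ | 13 | $9360000/625$ | $10^6$ |
| $\mathbb R$ | $G_2(3)$ | 14 | $8491392/4$ | $3\cdot10^6$ |
| $\mathbb R$ | $U_6(2)$ | 22 | $55180984320/4$ | $2\cdot10^{10}$ |
| $\mathbb R$ | $Co_3$ | 23 | $495766656000/2^{10}$ | $7\cdot10^{10}$ |
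| $\mathbb R$ | $Co_2$ | 23 | $42305421312000/2^{18}$ | $7\cdot10^{10}$ |

**Orbits from classical configurations.** An $S$-invariant set of $r$ lines gives a $\Gamma$-orbit of at most $r[\Gamma:S]$ lines. The following configurations are standard [At, Co].

| $F$ | $L$ | $d$ | invariant set of lines | $[\Gamma:S]\le$ | $T_F(d)\ge$ |
|---|---|---|---|---|---|
| $\mathbb R$ | $U_4(2)$ | 6 | 36 root lines of $E_6$ | 2 | 607 |
| $\mathbb R$ | $S_6(2)$ | 7 | 63 root lines of $E_7$ | 1 | 1822 |
| $\mathbb R$ | $2.A_8$, $2.A_9$, $2.S_6(2)$, $2.O_8^+(2)$ | 8 | 120 root lines of $E_8$ | 6 | 5467 |
| $\mathbb R$ | $2.Co_1$ | 24 | 98280 minimal lines of the Leech lattice | 1 | $10^{11}$ |
| $\mathbb C$ | $3.A_6$ | 3 | 36 images of a fivefold axis of $A_5$ | 2 | 81 |
| $\mathbb C$ | $2.U_4(2)$ | 4 | 40 root lines of the reflection group $G_{32}$ | 2 | 729 |
| $\mathbb C$ | $6.U_4(3)$ | 6 | 126 root lines of the reflection group $G_{34}$ | 8 | 59049 |
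| $\mathbb C$ | $6.Suz$ | 12 | 32760 minimal lines of the complex Leech lattice | 2 | $10^{10}$ |
| $\mathbb H$ | $2.A_5$, $2.A_6$ | 4 | 6 vertices of a regular simplex in $\mathbb HP^1\cong\mathbb S^4$ | 4 | 29 |
| $\mathbb H$ | $2.J_2$ | 6 | 315 quaternionic root lines | 2 | 1440 |

The index bounds come from $|\operatorname{Out}S|$, except for $3.A_6$. In that case the real character of $V$ takes the distinct values $1\pm\sqrt5$ on the two classes of elements of order $5$. Odd permutations exchange these classes. So $\Gamma\neq\operatorname{Aut}A_6$, and $[\Gamma:S]\le2$.

Every row contradicts the claim. This proves Proposition 4. ∎

## 5. Proof of Theorem A

For $N\ge5$, combine Lemma 2 with Propositions 3 and 4.

For $N=3$, an irreducible non-transitive group is finite and has an orbit of at most $12$ points. Comparing areas gives $\cos D(G)\le5/6$, so $D(G)>\arcsin\frac13$.

For $N=4$, the bound $\varepsilon_0$ is due to [DGMS]. We give a short proof of the more precise statement.

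Identify $V$ with $\mathbb H$. Choose $2O$ and $2I$ to contain the standard group $2T$. Then $2O\cdot2I=2I\cup e^{i\pi/4}\,2I$ as a subset of $\mathbb S^3$. Up to order and signs, the elements of $2I$ have coordinates
$$(1,0,0,0),\qquad \tfrac12(1,1,1,1),\qquad \tfrac12(\phi,1,\phi^{-1},0),$$
where $\phi$ is the golden ratio. So the inner product of $e^{i\pi/8}$ with any element of $2O\cdot2I$ is at most
$$\tfrac\phi2\cos\tfrac\pi8+\tfrac12\sin\tfrac\pi8<0.939<\tfrac{\sqrt8}3 .$$
Thus:

> $(*)$ If a $G$-orbit lies in an isometric copy of the set $2O\cdot2I$, then $D(G)>\arcsin\frac13$.

We may assume that $G$ is irreducible. Let $A$ and $B$ be the two projections of the preimage of $G\cap SO(4)$ in $Sp(1)\times Sp(1)$. Both are proper subgroups. Otherwise $G^0$ would be transitive, or it would be a diagonal $SO(3)$, whose fixed line is $G$-invariant. Every proper closed subgroup of $Sp(1)$ is conjugate into $\mathrm{Pin}(2)$, $2O$ or $2I$.

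Suppose that $G\not\subset SO(4)$. Then $A$ and $B$ are conjugate, and we may assume that $A=B$. Each orientation-reversing element of $G$ has the form $x\mapsto a\bar xb$, where $a$ and $b$ normalize $A$. So the orbit of $1$ lies in the normalizer of $A$. This normalizer is a proper subgroup, because $A=\{\pm1\}$ would make $G$ reducible. Now $(*)$ applies, or the orbit lies in a conjugate of $\mathrm{Pin}(2)$. In the latter case $D(G)\ge\pi/4$.

Suppose that $G\subset SO(4)$. If both $A$ and $B$ are binary polyhedral, then $(*)$ applies. Otherwise, after conjugating in $O(4)$, we have $G\subset\mathrm{Pin}(2)\cdot B$. The Hopf map gives
$$\mathbb S^3/(\mathrm{Pin}(2)\cdot B)=\mathbb S^2(\tfrac12)/(\pm\bar B),$$
where $\bar B$ is the image of $B$ in $SO(3)$. The diameter is at least $\pi/4$ if $B\subset\mathrm{Pin}(2)$. It is at least $\frac12\arccos(1/\sqrt3)>\arcsin\frac13$ if $B\subset2O$.

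For $B=2I$ the group is $G_*$. Its quotient is the spherical triangle with angles $\pi/2,\pi/3,\pi/5$, scaled by $\frac12$. The diameter is the length of the hypotenuse, which is $\varepsilon_0$. ∎

## 6. High dimensions

For a subset $X$ of a complex vector space, put
$$\mathcal H_k(X)=\dim\operatorname{span}\{x^{\otimes k}:x\in X\}.$$
This is subadditive under unions and submultiplicative under tensor products of sets. It is at most $r$ if $X$ lies in $r$ lines. If $X$ is the cone of highest weight vectors in an irreducible module $V_\lambda$, then $\mathcal H_k(X)=\dim V_{k\lambda}$.

**Lemma 5.** *For every unit vector $x\in V_{\mathbb C}$ and every $k\ge1$,*
$$\cos D(G)\le2\eta,\qquad\text{where }\ \eta=\sqrt{k/N}\,\big(2\mathcal H_k(Gx)\big)^{1/(2k)}.$$

*Proof.* Let $\Pi$ be the orthogonal projection of $\mathrm{Sym}^kV_{\mathbb C}$ onto the span of the tensors $(gx)^{\otimes k}$. For a uniformly random unit vector $y\in V_{\mathbb C}$, Schur's lemma gives
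$$\mathbb E\,|\Pi y^{\otimes k}|^2=\mathcal H_k(Gx)\Big/\binom{N+k-1}k\le\tfrac12\eta^{2k}.$$
The same holds for $\bar y$. So some $y$ satisfies $|\langle gx,y\rangle|\le\eta$ and $|\langle gx,\bar y\rangle|\le\eta$ for all $g\in G$.

Multiply $x$ and $y$ by phases so that their real parts have length at least $1/\sqrt2$. Then $\langle g\operatorname{Re}x,\operatorname{Re}y\rangle\le\eta$ for all $g$. Normalizing the two real parts proves the lemma. ∎

**Lemma 6.** *Let $U(1)\subset H\subset U(n)$ be irreducible, with $n\ge2$ and $H/U(1)$ finite. Suppose that every closed normal subgroup of $H$ is irreducible or lies in $U(1)$. Then $H$ has an orbit of at most $\exp(C\log^2n)$ complex lines.*

*Proof.* Let $E/U(1)$ be a minimal normal subgroup of $H/U(1)$. Then $E$ is irreducible, so its centralizer is $U(1)$.

Suppose that $E/U(1)$ is an elementary abelian $p$-group. Its order is then $n^2$. Lift a basis to at most $2\log_2n$ elements of order $p$. An element of $H/U(1)$ is determined by how it conjugates these lifts. Each lift has at most $pn^2\le n^3$ possible images. So $|H/U(1)|\le n^{6\log_2n}$.

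Otherwise $S^t\le H/U(1)\le\operatorname{Aut}(S^t)$ for a nonabelian simple group $S$. The space $\mathbb C^n$ is a tensor product of $t$ irreducible projective $S$-modules of a common dimension $d\ge2$. The index of $S^t$ is at most $t!\,|\operatorname{Out}S|^t$. Taking tensor products of lines, it suffices to find in each factor an $S$-orbit $\mathcal O$ of lines with
$$|\mathcal O|\,|\operatorname{Out}S|\le\exp(C\log^2d).$$

Finitely many groups $S$ can be absorbed in the constant. If $S$ is of Lie type, of rank $r$ over $\mathbb F_q$, then $q^r\le d^{\,C}$ by [LS], while $|\operatorname{Aut}S|\le q^{Cr^2}$. So any line will do.

It remains to treat $S=A_m$ with $m\ge8$, acting through its double cover. Each $3$-cycle has a unique lift of order $3$, and the lifts of disjoint $3$-cycles commute. Since $\lfloor m/3\rfloor$ such lifts generate a faithfully acting elementary abelian group, we have $m\le3d+2$.

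Choose $s$ maximal such that the lifts of some $s$ disjoint $3$-cycles have a common eigenvector $x$ with all eigenvalues different from $1$. Conjugation in $A_m$ can invert any even number of these cycles while fixing the others. This produces $2^{s-1}$ distinct joint eigenvalues, so $s\le1+\log_2d$.

By maximality, the lift of any further disjoint $3$-cycle acts trivially on the joint eigenspace containing $x$. Hence $A_{m-3s}$ fixes the line $\mathbb Cx$. Its orbit has at most $m^{3s}\le\exp(C\log^2d)$ elements. ∎

Call a simple ideal of $\mathfrak g$ *large* if it is isomorphic to $\mathfrak{so}(u)$, $\mathfrak{su}(u)$ or $\mathfrak{sp}(u/2)$ with $u>2\sqrt N$. In each case $u$ is the dimension of the natural complex module.

**Proposition 7.** *Let $G$ be irreducible and $N$ sufficiently large.*

1. *If $G$ is finite, then $\cos D(G)\le CN^{-1/2}\log N$.*
2. *If $\mathfrak g$ has no large ideal, then $\cos D(G)\le CN^{-1/4}$.*
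3. *If $\mathfrak g$ has a large ideal, then $N$ has a divisor $M\ge2$ with $\cos D(G)\le M^{-1/2}$ and $\dim(V/G)\le2M^2$.*

*Proof of 1 and 2.* An irreducible summand of $V_{\mathbb C}$ is induced from a primitive module $W$ of a subgroup $H$ of index at most $N$.

If a closed normal subgroup of $H$ acts on $W$ neither irreducibly nor by complex scalars, then Clifford theory gives a nontrivial tensor decomposition preserved by $H$. The actions on its factors are again primitive. Repeating this, we obtain
$$W=W_1\otimes\cdots\otimes W_s,$$
with $H$ acting through $H_1\otimes\cdots\otimes H_s$. Here $U(1)\subset H_i\subset U(W_i)$, the group $H$ surjects onto $H_i/U(1)$, and every closed normal subgroup of $H_i$ is irreducible or lies in $U(1)$.

If $H_i/U(1)$ is finite, choose a unit vector $x_i\in W_i$ using Lemma 6. Otherwise $H_i^0$ is irreducible, and we let $x_i$ be a unit highest weight vector. In this case $W_i$ is a tensor product of irreducible modules $V_\lambda$ for the simple factors of $H_i^0$. The orbit $H_ix_i$ consists of tensor products of highest weight vectors.

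Put $x=\bigotimes x_i$. Since $\sum\log^2\dim W_i\le\log^2N$, we get
$$\log\mathcal H_k(Gx)\le C\log^2N+\sum_\lambda\log\dim V_{k\lambda}.\tag{5}$$
The sum runs over all the factors $V_\lambda$ just described. The product of their dimensions is at most $N$.

If $G$ is finite, the sum is empty. Lemma 5 with $k=\lceil\log^2N\rceil$ proves part 1.

For part 2, take $k=\lceil\sqrt N\rceil$. By Lemma 5, it suffices to show that the sum in (5) is $O(\sqrt N)$.

There are at most $\log_2N$ factors. A factor of dimension at most $N^{1/4}$ contributes at most $N^{1/4}\log(k+1)$, because $V_{k\lambda}\subset\mathrm{Sym}^kV_\lambda$. At most three factors have larger dimension. Consider one of them, for a simple algebra of rank $r$.

If $r\le N^{1/5}$, then Weyl's formula gives $\dim V_{k\lambda}\le k^{2r^2}\dim V_\lambda$, since there are at most $2r^2$ positive roots. The contribution is $O(N^{2/5}\log N)$.

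If $r>N^{1/5}$, then the algebra is classical and $\dim V_\lambda<r^5$. It is isomorphic to an ideal of $\mathfrak g$, so its natural module $Y$ has dimension at most $2\sqrt N$.

For large $r$, only the first five fundamental modules, and their duals in type $A$, can have dimension below $r^5$. For each of these weights $\omega$, restriction to a Levi subalgebra of type $A_{r-6}$ gives $\dim V_{6\omega}\ge\binom r6>r^5$. So only these Dynkin labels of $\lambda$ can be nonzero, and each is at most $5$.

In the standard coordinates, $\lambda$ therefore has at most ten nonzero entries $\lambda_j$. They are integers with $|\lambda_j|\le25$. By Pieri's rule, $V_{k\lambda}$ is a constituent of $\bigotimes_j\mathrm{Sym}^{k|\lambda_j|}Y_j$, where each $Y_j$ is $Y$ or $Y^*$. Hence
$$\dim V_{k\lambda}\le2^{10(\dim Y+25k)}.$$
The contribution is $O(\sqrt N)$, which proves part 2.

*Proof of 3.* Let $K=K_1\cdots K_s$ be the connected normal subgroup generated by the $G$-conjugates of a large ideal. Its fixed space is $G$-invariant, hence zero.

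For large $u$, consider a nontrivial irreducible complex $K$-module that is not the natural module of a single factor or its dual. It has dimension at least $u(u-1)/2-1>N$, so it does not occur in $V_{\mathbb C}$. Consequently
$$V=\bigoplus_{j=1}^sF^{\,l\times m_j},\qquad (F,l)=(\mathbb R,u),\ (\mathbb C,u)\ \text{or}\ (\mathbb H,u/2).$$
Here $K_j$ acts on the $j$th summand by left multiplication, and trivially on the others.

The integer $M=\sum m_j=N/(l\dim_{\mathbb R}F)$ divides $N$, and $M\le N/u<l$. Lemma 2 gives $\cos D(G)\le M^{-1/2}$.

Since $m_j<l$, the $K$-orbits are determined by the Gram matrices of the columns in each summand. So $\dim(V/G)\le\sum2m_j^2\le2M^2$. If $M=1$, then $K$ is transitive, which is excluded. ∎

### Proof of Theorem C

The bound
$$\cos D(G)\le\max\{CN^{-1/4},\,p^{-1/2}\}\tag{6}$$
is trivial for reducible $G$. It holds for bounded $N$ once $C$ is large enough. In all other cases it follows from Proposition 7.

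Now let $G$ be the group $O(N/p)^p$, extended by the permutations of the $p$ blocks. Its quotient is the spherical chamber $x_1\ge\dots\ge x_p\ge0$. The vertices of this chamber are the vectors $(1,\dots,1,0,\dots,0)/\sqrt a$ with $a$ ones. Their least inner product is $p^{-1/2}$. Since every point of the chamber is a nonnegative combination of the vertices,
$$\cos D(G)=p^{-1/2}.\tag{7}$$

If $N\ge C^4p^2$, then the right side of (6) is $p^{-1/2}$, which proves the formula for $\varepsilon(N)$. For large even $N$ this gives $\varepsilon(N)=\pi/4$. For large odd $N$, (6) gives $\varepsilon(N)\ge\arccos(1/\sqrt3)>\pi/4$. ∎

### Proof of Theorem B

Again we may assume that $G$ is irreducible and $N$ is large. In case 2 of Proposition 7 we have $c<N$. In case 3 we have $M\ge\sqrt{c/2}$. Both give $\cos D(G)\le Cc^{-1/4}$. The bound for finite groups is case 1.

The computation of (7), with $N$ blocks of size one, shows that the group of signed permutation matrices has $\cos D(G)=N^{-1/2}$. So the bound for finite groups is optimal up to the logarithm.

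To see that the exponent $1/4$ is optimal, let $O(m)$ act on real $m\times m$ matrices from the left. Let the signed permutation matrices $\gamma$ act from the right. Then $c=m(m+1)/2-1$. For matrices $x,y$ of Hilbert–Schmidt norm one,
$$\max_{a\in O(m)}\langle ax\gamma,y\rangle=\|x\gamma y^T\|_{\mathrm{trace}}\ge\|x\gamma y^T\|_{\mathrm{HS}}.$$
By Schur's lemma, the mean over $\gamma$ of the square of the right side is $1/m$. Therefore
$$\cos D(G)\ge m^{-1/2}\ge(2c)^{-1/4}$$
for all $m\ge2$. ∎
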